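\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bM}{{\bf M}}
\newcommand{\bN}{{\bf N}}
\newcommand{\bA}{{\bf A}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Sat}{\overline{\Gamma\backslash X}^{S}_{\rm max}}

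\title[Mass of cusp forms on compactifications]{Mass of cusp forms on compactifications of locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\backslash X$ be an irreducible non-compact congruence locally symmetric space, of any type and rank. We study weak limits, on the maximal Satake compactification, of the probability measures attached to cusp forms. If the forms are Hecke eigenfunctions at $m$ split primes, and their Satake parameters there do not degenerate, then the boundary receives mass $O(m^{-1/2})$. Any infinite set of such primes therefore prevents escape of mass. We use no bound towards the Ramanujan conjecture and assume nothing at the real place. The main tool is a Bessel inequality for Poincar\'e series that holds far below the cusps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

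\subsection{Background and Motivations}
Two families of probability measures on an arithmetic locally symmetric space $\Gamma\backslash X$ have been studied by means of measure rigidity: homogeneous measures, and the measures $|\varphi|^2d\vol$ attached to automorphic forms. When $\Gamma\backslash X$ is not compact, rigidity describes only the part of a limit that stays in $\Gamma\backslash X$. The rest lies on the boundary of a compactification, such as the maximal Satake compactification
\[
\Sat=\Gamma\backslash X\cup\coprod_{\bP}\Gamma_P\backslash X_P .
\]

For homogeneous measures the boundary behaviour is now understood. Building on work of Mozes and Shah \cite{MS}, Daw, Gorodnik and Ullmo \cite{DGU} conjectured that every limit is homogeneous on a single boundary component, and they later proved this \cite{DGUL}.

This paper treats the same question for cusp forms. The arithmetic form of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that the boundary receives no mass. On the modular surface this was the point left open by Lindenstrauss \cite{Lin}, and Soundararajan \cite{Sou} settled it using the multiplicativity of Fourier coefficients. Zaman \cite{Zam} extended his argument to Hilbert modular varieties, and de Faveri and Shem-Tov \cite{FS} to a congruence hyperbolic $4$-manifold. These results concern groups of rational rank one and use the Hecke operators at almost all primes. In higher rank, escape of mass is a recognised obstruction \cite{SV}. Brooks and Lindenstrauss \cite{BL} asked whether, on a surface, a single Hecke operator suffices to exclude it. Recently Cohen, Li and Tao \cite{CLT} bounded the mass of a Laplace eigenfunction in the cusps of a hyperbolic surface by its mass in a compact set, without Hecke operators.

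We prove the following theorem, stated precisely as Theorem \ref{main}. A sequence of Hecke eigenfunctions is called \emph{non-degenerate at $p$} if its Satake parameters at $p$ accumulate only at regular parameters, or if their absolute values range over a finite set.

\begin{teo}\label{intro}
Let $\Gamma\backslash X$ be an irreducible non-compact congruence locally symmetric space. Consider a sequence of $L^2$-normalised cusp forms that are Hecke eigenfunctions, and non-degenerate, at $m$ good split primes. Then every weak limit of their measures on $\Sat$ gives the boundary mass at most $C/\sqrt m$, where $C$ depends only on $\Gamma$. If there are infinitely many such primes, no mass escapes.
\end{teo}

The group may be of any type, including $E_8$, and the primes may be arbitrarily sparse. The forms need not be eigenfunctions of any differential operator, so Maass forms, holomorphic forms of growing weight and microlocal lifts are treated together. The first alternative in the definition allows the parameters to be as far from tempered as unitarity permits. It is a $p$-adic counterpart of the non-degeneracy imposed at the real place in \cite{SV}. The second holds for tempered forms, and Arthur's conjectures predict that it always holds.

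We do not remove the non-degeneracy hypothesis, so the general conjecture remains open. A counterexample would have to be very special. After extracting a subsequence, at all but finitely many split primes its Satake parameters would converge to a singular parameter, and would do so through parameters that violate Arthur's conjectures.

\subsection{Overview of the results}
Section \ref{s2} fixes notation and recalls the results that we quote. Section \ref{s3} contains the main theorem and its consequences.

Section \ref{s4} is local. Theorem \ref{local} says that an unramified representation cannot occur discretely in a representation unitarily induced from a parabolic subgroup, except through the part on which the unipotent radical acts trivially. The reason is that an open hemisphere of the Tits building contains no pair of opposite points (compare \cite{Ser}). We deduce that, high in a cusp, a Hecke eigenfunction has a definite part of its mass on frequencies divisible by a large power of $p$, and that its mass reappears at lower heights. The recurrence used here goes back to Andrianov \cite{And}, and the idea of exploiting divisibility of frequencies is Soundararajan's.

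Sections \ref{s5}--\ref{s7} involve no Hecke eigenfunctions. Below a cusp, the horospheres of a rational parabolic subgroup cover the space exponentially many times. We show that functions with highly divisible frequencies nevertheless behave as if these sheets were disjoint. Section \ref{s5} proves a spectral gap for two unipotent arithmetic progressions in $\SL_2(\RR)$, by the method of Bourgain and Gamburd \cite{BG} in the form developed in \cite{BY} and \cite{BIS}. Section \ref{s6} deduces that two distinct sheets are almost orthogonal. Section \ref{s7} sums over all sheets and all scales, giving the Bessel inequality of Theorem \ref{bessel}.

Section \ref{s8} combines these results. The mass at height about $L$ is reproduced about $\sqrt m$ times below the cusp, and the Bessel inequality bounds the total mass of all the copies.

\section{Preliminaries}\label{s2}

\subsection{Algebraic groups and heights}
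Let $\bG$ be a simply connected, almost $\QQ$-simple, $\QQ$-isotropic algebraic group, and let $G=\bG(\RR)$. Let $K$ be a maximal compact subgroup of $G$ and put $X=G/K$. Let $K_f$ be a compact open subgroup of $\bG(\AAA_f)$, of volume one, and put $\Gamma=\bG(\QQ)\cap K_f$. By strong approximation,
\[
\Gamma\backslash G=\bG(\QQ)\backslash\bG(\AAA)/K_f .
\]
Shrinking $K_f$ at finitely many primes, we may assume that $K_f=\prod K_p$ and that $KK_f$ lies in a maximal compact subgroup ${\bf K}$ of $\bG(\AAA)$ for which the Iwasawa decomposition holds.

Fix a faithful representation of $\bG$, a $K$-invariant Euclidean norm and a $K_f$-stable lattice. Using operator norms, put
\[
\|g\|=\prod_v\max(\|g_v\|_v,\|g_v^{-1}\|_v),\qquad g\in\bG(\AAA).
\]
This height is submultiplicative and bi-invariant under $KK_f$. We write $\|g\|_S$ for the product over a set $S$ of primes. Rational points are embedded diagonally, and $\gamma_\infty,\gamma_f$ are the components of $\gamma$.

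The letters $c,C$ denote positive constants that may change from line to line. They, and implied constants, depend only on $\bG$, $K_f$ and the choices made in this section. In particular they never depend on the finite set $S$ of primes used below. The meaning of ``large'' may depend on $S$.

\subsection{Parabolic subgroups}\label{parab}
Fix a minimal $\QQ$-parabolic subgroup $\bP_0$ with unipotent radical $\bN_0$, a maximal split torus in it, and the corresponding set $\Delta$ of simple roots. Let $\alpha\in\Delta$ and let $\bP=\bM\bN$ be the associated maximal parabolic subgroup. Let $\bA$ be the split centre of $\bM$, and $z$ a cocharacter of $\bA$ with $\langle\alpha,z\rangle>0$.

Grade the Lie algebra $\fn=\bigoplus_{d\geq1}\fg_d$ of $\bN$ by the coefficient of $\alpha$, and fix a graded lattice $\fn(\ZZ)$. The simple root spaces $\fg^\beta$ generate the Lie algebra of $\bN_0$. Hence
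\begin{equation}\label{gen}
\fg_1={\rm span}\ \Ad(\bN_0\cap\bM)\fg^\alpha,\qquad \fg_d=[\fg_1,\fg_{d-1}]\quad(d\geq2).
\end{equation}

We work on the cover $Y=\bP(\QQ)\backslash\bG(\AAA)/K_f$ of $\Gamma\backslash G$. Let $\delta_P$ be the modulus character of $\bP$. For $g=bk\in\bP(\AAA){\bf K}$, put
\[
h(g)=\log\delta_P(b),\qquad
\rho(g)=\inf\{\log\|xg\|:x\in\bN(\AAA)\bA(\AAA)\bM(\QQ)\}.
\]
These are functions on $Y$. Every $y\in Y$ has a representative
\begin{equation}\label{rep}
uag_0,\qquad u\in\bN(\AAA),\quad a\in\bA(\RR)^+,\quad \|g_0\|\ll e^{\rho(y)},
\end{equation}
and then $h(a)=h(y)+O(1+\rho(y))$. In particular, if $|h(y)|,\rho(y)\leq T$ with $T\geq1$, then $y$ has a representative of height at most $e^{CT}$.

We call a measurable, relatively compact set $\Omega\subset Y$ \emph{saturated} if its preimage in $\bG(\AAA)$ is left $\bN(\AAA)$-invariant. The formula $\inf_{\gamma\in\bP(\QQ)}\log\|g^{-1}\gamma g'\|$ defines a pseudo-distance on $Y$. The $t$-neighbourhood $\Omega^{(t)}$ of a saturated set is saturated. We write $\|f\|_\Omega$ for the $L^2$-norm on $\Omega$.

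\subsection{Reduction theory}
We use the results of \cite[I.2.1, I.2.2]{MW}.

\begin{lem}\label{windows}
There are $c_0>0$ and saturated sets $\Omega_L\subset Y$, indexed by the large powers $L$ of $2$, with the following properties.
\begin{enumerate}
\item[(i)] On $\Omega_L^{(c_0L)}$ we have $|h|,\rho\ll L$.
\item[(ii)] For $\varphi\in L^2(\Gamma\backslash G)$ we have $\sum_L\|\varphi\|^2_{\Omega_L^{(c_0L)}}\ll\|\varphi\|^2$.
\item[(iii)] For any $L_0$, the images of the $\Omega_L$, for $L\geq L_0$ and $\alpha\in\Delta$, cover the complement of a compact subset of $\Gamma\backslash G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H_0$ be the logarithmic Iwasawa projection for $\bP_0$. Let $\mathfrak S^P$ be a left $\bN(\AAA)$-invariant Siegel domain for $\bP(\QQ)\backslash\bG(\AAA)$, so that the simple roots other than $\alpha$ are bounded below on $H_0(\mathfrak S^P)$. Let $\Omega_L$ be the image of the set of $g\in\mathfrak S^P$ with $\alpha(H_0(g))\geq L$ and $\beta(H_0(g))\leq2L$ for all $\beta\in\Delta$. Properties (i) and (iii) follow.

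For $g\in\mathfrak S^P$ and a fundamental weight $\varpi$ we have
\[
\varpi(H_0(g))=\sup_{\gamma\in\bP(\QQ)}\varpi(H_0(\gamma g))+O(1).
\]
Hence $H_0$ differs by $O(1+t)$ at two points of $\mathfrak S^P$ whose images are at distance $t$. For small $c_0$, all representatives in $\mathfrak S^P$ of points of $\Omega_L^{(c_0L)}$ therefore satisfy $L/2\leq\alpha(H_0(g))\leq3L$. So these sets have bounded overlap and lie in the image of a Siegel set for $\bG$. The Siegel property gives (ii).
\end{proof}

\subsection{Expanding horospheres}
Let $K_f(q)$ be the principal congruence subgroup of $K_f$ of level $q$.

\begin{teo}\label{horo}
Let $\Psi$ be a function on $\bG(\QQ)\backslash\bG(\AAA)/K_f(q)$ with mean $\overline\Psi$, whose right derivatives of order at most $C$ are bounded by $1$. For $a\in\bA(\RR)^+$ with $h(a)\leq0$,
\[
\int_{\bN(\QQ)\backslash\bN(\AAA)}\Psi(ua)\,du=\overline\Psi+O(q^Ce^{ch(a)}).
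\]
\end{teo}

This is the usual consequence of exponential mixing \cite[Proposition 2.4.8]{KM}, applied to each bounded piece of the closed orbit. By property $(\tau)$ \cite{Clo}, the rate of mixing is independent of $q$. The level enters only through the degree of the cover, which is $O(q^C)$.

\subsection{Good primes and Satake parameters}\label{good}
A prime $p$ is \emph{good} if the following hold: $\bG$ splits over $\QQ_p$; $K_p=\bG(\ZZ_p)$ is hyperspecial; and, for every $\alpha$, the data $\bP,\bM,z$ have good reduction and $\bN(\ZZ_p)=\exp\fn(\ZZ_p)$. All but finitely many primes at which $\bG$ splits are good, so the good primes have positive density.

For such $p$, write $G_p,P_p,M_p,N_p$ for the groups of $\QQ_p$-points. Choose a Borel subgroup $B\subset P_p$ and a split maximal torus in $B\cap M_p$, both defined over $\ZZ_p$. Let $X_*$ be the cocharacter lattice, $W\supset W_M$ the Weyl groups of $G_p$ and $M_p$, and $\cI$ the Iwahori subgroup. Put $r=|W|$, which is independent of $p$.

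An eigenfunction of the Hecke algebra of $(G_p,K_p)$ has the eigenvalues of the spherical vector of a normalised induced representation $\Ind_B^{G_p}\lambda$. The unramified character $\lambda$, defined up to $W$, is its \emph{Satake parameter}. We call $\lambda$ \emph{regular} if its stabiliser in $W$ is trivial, and \emph{singular} otherwise. We call it \emph{unitarisable} if its spherical function is positive definite, as it is for eigenfunctions in $L^2(\Gamma\backslash G)$. Unitarisable parameters form a compact set and satisfy $\bar\lambda^{-1}\in W\lambda$.

\subsection{Divisibility of frequencies}\label{proj}
When $p$ is fixed we write $z$ for $z(p)\in M_p$. The space $Y$ is the quotient by $\bP(\ZZ_p)$ of
\[
\widetilde Y=\bP(\QQ)\backslash(P_p\times\bG(\AAA^p))/K_f^p ,
\]
where $P_p$ carries left Haar measure. The formula $\tau(b)F=\delta_P(b)^{-1/2}F(\cdot\,b)$ defines a unitary representation of $P_p$ on $L^2(\widetilde Y)$.

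In any unitary representation of $P_p$, let $\Pi_{p^k}$, for $k\geq0$, denote averaging over $z^{-k}\bN(\ZZ_p)z^k$. These compact groups are normalised by $\bP(\ZZ_p)$, contain $\exp(p^{-k}\fn(\ZZ_p))$, and exhaust $N_p$.

We obtain orthogonal projections $\Pi_{p^k}$ of $L^2(Y)$. They commute with multiplication by the indicator functions of saturated sets, so they also act on $L^2_{\rm loc}(Y)$. They commute with taking the constant term along $\bN$, and with the projections and Hecke operators at other primes. An \emph{$S$-number} is a positive integer whose prime factors lie in $S$. If $S$ consists of good primes and $n=\prod p^{k_p}$ is an $S$-number, put $\Pi_n=\prod\Pi_{p^{k_p}}$. For $\SL_2(\ZZ)$, the projection $\Pi_n$ retains the Fourier coefficients whose index is divisible by $n^{\langle\alpha,z\rangle}$.

Right translation by $z$ acts on saturated sets. It preserves $\rho$ and lowers $h$ by $\kappa\log p$, where $\kappa>0$ is independent of $p$.

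\subsection{Flattening}
Regard ${\rm PSL}_2(\RR)$ as a matrix group through its adjoint representation. Let $B_s$ be the ball of radius $s$ about the identity, $H^{[s]}$ the $s$-neighbourhood of a subgroup $H$, and $P_\delta$ the $L^1$-normalised indicator function of $B_\delta$.

\begin{teo}[{\cite[Lemma 4.1]{BIS}}]\label{flat}
Given $a,b>0$ there is $\epsilon>0$ such that the following holds for small $\delta$. Let $\mu$ be a symmetric probability measure supported in $B_{\delta^{-\epsilon}}$ with $\|\mu*P_\delta\|_2\geq\delta^{-a}$. Suppose that $(\mu*\mu)(H^{[s]})\leq\delta^{-\epsilon}s^b$ for all $s\geq\delta$ and all proper closed connected subgroups $H$. Then
\[
\|\mu*\mu*P_\delta\|_2\leq\delta^\epsilon\|\mu*P_\delta\|_2 .
\]
\end{teo}

\section{Formulating the results}\label{s3}

\subsection{The maximal Satake compactification}
The space $\Sat$ is compact and metrisable, and contains $\Gamma\backslash X$ as a dense open subset \cite[III.11]{BJ}. We write $\partial$ for the complement. We use nothing else about it, so what follows applies equally to the Baily--Borel compactification when $X$ is hermitian.

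By a \emph{cusp form} we mean any $\varphi\in L^2(\Gamma\backslash G)$ whose constant terms along proper rational parabolic subgroups vanish. If $\|\varphi\|=1$, let $\mu_\varphi$ be the pushforward of $|\varphi|^2dg$ to $\Sat$.

\subsection{Main theorem}

\begin{defini}
Let $p$ be a good prime. A sequence $(\varphi_i)$ of cusp forms is non-degenerate at $p$ if each $\varphi_i$ is a Hecke eigenfunction at $p$ and the Satake parameters $\lambda_i$ satisfy one of the following conditions:
\begin{enumerate}
\item[(a)] every accumulation point of $(\lambda_i)$ is regular;
\item[(b)] the characters $|\lambda_i|$ belong to a finite set.
\end{enumerate}
\end{defini}

\begin{teo}\label{main}
There is $C=C(\bG,K_f)$ with the following property. Let $(\varphi_i)$ be a sequence of cusp forms of norm one that is non-degenerate at $m\geq1$ good primes. Then every weak limit $\mu$ of $(\mu_{\varphi_i})$ satisfies
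\[
\mu(\partial)\leq Cm^{-1/2}.
\]
In particular, if the sequence is non-degenerate at infinitely many good primes, then $\mu(\Gamma\backslash X)=1$.
\end{teo}

\subsection{Consequences}
Every sequence of Hecke eigenforms has a subsequence along which the measures and all the Satake parameters converge. Condition (a) gives the following.

\begin{cor}
Suppose that $\mu_{\varphi_i}\to\mu$ and that, for every good $p$, the Satake parameters of the $\varphi_i$ converge to $\lambda_p$. If $\mu(\partial)=\epsilon>0$, then at most $C^2\epsilon^{-2}$ of the $\lambda_p$ are regular.
\end{cor}

Condition (b) gives the next statement.

\begin{cor}
Let $S$ be any infinite set of good primes. The measures $\mu_\varphi$ form a tight family on $\Gamma\backslash X$ when $\varphi$ ranges over either
\begin{enumerate}
\item[(i)] the normalised cusp forms that are Hecke eigenfunctions with tempered parameter at every $p\in S$; or
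\item[(ii)] the normalised cusp forms with prescribed, arbitrary Hecke eigenvalues at the primes of $S$.
\end{enumerate}
\end{cor}

Case (ii) includes the $K_f$-fixed unit vectors of any cuspidal automorphic representation of $\bG$.

\section{The criterion for invariance under the unipotent radical}\label{s4}

Fix a good prime $p$. Let $\cV=C_c(G_p/K_p)$, and let $v\in\cV$ be the indicator function of $K_p$. Let $\cV_\lambda$ be the largest quotient of $\cV$ in which $v$ is a Hecke eigenvector with parameter $\lambda$. It is admissible, and it is spanned by $P_pv$.

On any smooth representation of $P_p$, put
\[
U=\delta_P(z)^{-1/2}\int_{\bN(\ZZ_p)}uz\,du .
\]
In a representation of $G_p$, this operator preserves the $\cI$-fixed vectors.

\subsection{The criterion}
For a Hermitian form $\cB$ we write $\cB(x)=\cB(x,x)$.

\begin{teo}\label{local}
Let $\cB$ be a positive semidefinite Hermitian form on $\cV_\lambda$ such that $\cB(bx)=\delta_P(b)\cB(x)$ for all $b\in P_p$. Then $\cB(ux-x)=0$ for all $u\in N_p$ and $x\in\cV_\lambda$.
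\end{teo}

\begin{proof}
Let $\ell:\cV_\lambda\to\mathcal H$ be the separated completion for $\cB$. Then $\tau(b)=\delta_P(b)^{-1/2}b$ is a unitary representation of $P_p$ on $\mathcal H$, and its $N_p$-fixed vectors form a subrepresentation. After projecting to the orthogonal complement, we may assume that there are no such vectors, and we must show that $\cB=0$. Our assumption gives
\begin{equation}\label{decay}
\ell(U^kx)=\tau(z)^k\Pi_{p^k}\ell(x)\longrightarrow0\qquad(k\to\infty).
\end{equation}

Suppose that $\cB\neq0$. Then
\begin{equation}\label{average}
\langle x,x'\rangle=\int_{K_p}\cB(kx,kx')\,dk
\end{equation}
is a non-zero $G_p$-invariant form, being the integral of a density on $P_p\backslash G_p$. The quotient $\pi$ of $\cV_\lambda$ by its radical is the irreducible unramified representation with parameter $\lambda$. The integrand is locally constant, so $\ell$ factors through $\pi$. We shall find $x,x'\in\pi$ for which the integrand vanishes identically but $\langle x,x'\rangle\neq0$.

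\emph{Step 1: two models of $\pi$.}
Choose $\lambda$ in its orbit so that $|\lambda(a(p))|=p^{-\langle\nu,a\rangle}$ for $a\in X_*$, with $\nu$ dominant. Let $Q=M_QN_Q$ be the standard parabolic subgroup defined by $\nu$, and $\bar Q=M_Q\bar N_Q$ its opposite. Let $\sigma$ be the spherical summand of the representation of $M_Q$ induced from $\lambda/|\lambda|$, and put
\[
I=\Ind_Q^{G_p}(\sigma\otimes|\lambda|),\qquad I'=\Ind_{\bar Q}^{G_p}(\sigma\otimes|\lambda|^{-1}).
\]
By the Langlands classification \cite[VII.4]{Ren}, $\pi$ is the image of $I$ under the convergent integral $J\phi(g)=\int_{\bar N_Q}\phi(\bar ug)\,d\bar u$. The target of $J$ is the Hermitian dual of $I'$. As $\pi$ is unitary, we obtain a surjection $I'\to\pi$ such that the images $x,x'$ of $\phi\in I$ and $\phi'\in I'$ satisfy
\[
\langle x,x'\rangle=\int_{K_p}(J\phi(k),\phi'(k))_\sigma\,dk .
\]
Let $K'\subset K_p$ be a principal congruence subgroup. Take $\phi$ and $\phi'$ to be $K'$-fixed, supported on $QK'$ and $\bar QK'$ respectively, and equal at the identity to the same spherical unit vector of $\sigma$. Then $J\phi(1)$ is a positive multiple of $\phi(1)$, so $\langle x,x'\rangle\neq0$.

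\emph{Step 2: opposite points.}
Define $a(g)=\langle\nu,wz\rangle$ for $g\in BwP_p$, and $a'(g)=-\langle\nu,w'z\rangle$ for $g\in\bar Bw'P_p$. Identify characters with cocharacters by a rational $W$-invariant inner product. A multiple of $z$ is then the highest weight of a representation, and $P_p$ fixes the line of its highest weight vector $\xi$. Up to that multiple, $a(g)$ is the least value of $\nu$ on the weights occurring in $g\xi$, and $-a'(g)$ is the greatest.

It follows that $O=\{a\leq0\}$ and $O'=\{a'\leq0\}$ are open and cover $G_p$. They are left invariant under $Q$ and $\bar Q$ respectively, and right invariant under $P_p$. Choose $K'$ so small that each coset of $K'$ in $K_p$ lies in $O$ or in $O'$. Then, for each $k\in K_p$, either $k\phi$ is supported in $O$ or $k\phi'$ is supported in $O'$.

\emph{Step 3: $\ell$ kills functions supported in $O$.}
As $I$ is a direct summand of $\Ind_B^{G_p}\lambda$, we may regard $\ell$ as a map on the latter. Let $I_O$ be the $P_p$-stable space of functions in $\Ind_B^{G_p}\lambda$ supported in $O$. For $w\in W$, let $\phi_w$ be the $\cI$-fixed function supported on $Bw\cI$ with $\phi_w(w)=1$.

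The set $Bw\cI$ meets only the cells $Bw'B$ with $w'\geq w$, and it meets $BwB$ in $Bw(B\cap K_p)$ \cite[\S1]{Cas}. Since $O$ is an open union of cells, the $\phi_w$ with $w\in O$ form a basis of $E=I_O^{\cI}$. The restrictions to $BwB$ of the $B$-translates of $\phi_w$ span the compactly supported sections on that cell. By the Bruhat filtration, the $B$-translates of $E$ therefore span $I_O$.

The operator $U$ is triangular in this basis of $E$. Its diagonal entries are $\lambda(wz)$, of modulus $p^{-\langle\nu,wz\rangle}\geq1$. By \eqref{decay}, its powers tend to zero on $E/(E\cap\ker\ell)$. Hence $\ell(E)=0$, and so $\ell(I_O)=0$.

The same argument applies to $I'$ and $O'$, after left translation by the longest element $w_0$ of $W$, because $-w_0\nu$ is dominant. Thus, for every $k\in K_p$, one of $\ell(kx)$ and $\ell(kx')$ vanishes. By \eqref{average} we get $\langle x,x'\rangle=0$, a contradiction.
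\end{proof}

\subsection{Propagation of mass}
The next proposition is the only place where non-degeneracy is used.

\begin{prop}\label{propagate}
Let $\lambda_i\to\lambda$ be unitarisable parameters. Suppose that $\lambda$ is regular or that $|\lambda_i|$ is constant. For every $\epsilon>0$ there is $t>0$ such that the following holds for large $i$. If $f\in L^2_{\rm loc}(Y)$ is a Hecke eigenfunction at $p$ with parameter $\lambda_i$, then, for every saturated $\Omega$ and every $k\geq1$,
\[
\|f\|_\Omega\leq2^r\sum_{j=1}^r\|\Pi_{p^k}f\|_{\Omega z^{jk}}+\epsilon\sum_{j=0}^r\|f\|_{(\Omega z^{jk})^{(t)}} .
\]
\end{prop}

\begin{proof}
The rule $f_{gv}(y)=f(yg)$ extends linearly to a map $x\mapsto f_x$ on $\cV$, which factors through $\cV_{\lambda_i}$. We restrict the functions $f_x$ to $\widetilde Y$.

The Bernstein subalgebra $\CC[X_*]$ of the Iwahori--Hecke algebra acts on $\cV^{\cI}$ \cite{HKP}. We normalise it so that a dominant $a$ acts by $\delta_B(a(p))^{-1/2}a(p)$ followed by averaging over $\cI$. Then $z$ acts as $U$, and the centre $\CC[X_*]^W$ acts on $\cV_{\lambda_i}^{\cI}$ by evaluation at $\lambda_i$. In particular $\prod_{w\in W}(U-\lambda_i(wz))$ vanishes on this space.

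Write $v=v_i^0+v_i^1$ in $\cV_{\lambda_i}$, where $v_i^1$ is the component for the eigenvalues of $U$ of modulus less than one. Let $f=f^0+f^1$ be the corresponding decomposition. We claim that, for every $\epsilon'>0$, if $t$ and $i$ are large then
\begin{equation}\label{small}
\|f^1\|_\Omega\leq\epsilon'\|f\|_{\Omega^{(t)}}\qquad\text{for all $f$ and all saturated $\Omega$}.
\end{equation}

Granting this, note that $v_i^0$ is annihilated by a product of at most $r$ factors $1-\zeta^{-k}U^k$ with $|\zeta|\geq1$. Since $U^{l}$ acts on functions by $\tau(z)^l\Pi_{p^l}$, we obtain
\[
\|f^0\|_\Omega\leq2^r\sum_{j=1}^r\|\Pi_{p^{jk}}f^0\|_{\Omega z^{jk}}\leq2^r\sum_{j=1}^r\|\Pi_{p^k}f^0\|_{\Omega z^{jk}} .
\]
Together with \eqref{small}, this proves the proposition.

Suppose that \eqref{small} fails. Along a subsequence there are then $t_i\to\infty$, $f_i$ and $\Omega_i$ with $\|f_i\|_{\Omega_i^{(t_i)}}=1$ and $\|f_i^1\|_{\Omega_i}\geq\epsilon'$. We may assume that $\{w:|\lambda_i(wz)|<1\}$ is independent of $i$. We can write $v_i^1=e_iv$, where the $e_i$ converge to some $e$ in a finite-dimensional subspace of $\CC[X_*]$. Indeed, if $|\lambda_i|$ is constant, the two groups of eigenvalues of $U$ stay apart, and we take for $e_i$ a polynomial in $U$. If $\lambda$ is regular, we use Lagrange interpolation on the free orbit $W\lambda_i$.

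Put $\chi_i=\max(0,1-2\,{\rm dist}(\cdot,\Omega_i)/t_i)$ and
\[
\cB_i(x,x')=\int_{\widetilde Y}\chi_i\,f_{i,x}\overline{f_{i,x'}},\qquad x,x'\in\cV .
\]
Right translation by $b\in P_p$ changes $\chi_i$ by at most $2\log\|b\|/t_i$. As $\cV$ is spanned by $P_pv$, a subsequence of the $\cB_i$ converges pointwise to a form $\cB$ with $\cB(bx)=\delta_P(b)\cB(x)$. This form factors through $\cV_\lambda$, and $\cB(ev)\geq\epsilon'^2$. Let $\ell$ and $\tau$ be as in the proof of Theorem \ref{local}. By that theorem $\tau$ is trivial on $N_p$, so $\ell\circ U=\tau(z)\circ\ell$.

If $|\lambda_i|$ is constant, then $ev$ is annihilated by a polynomial in $U$ whose roots have modulus less than one. Since $\tau(z)$ is unitary, $\ell(ev)=0$, a contradiction.

Suppose that $\lambda$ is regular. Then $ev$ is a sum of eigenvectors of $\CC[X_*]$, and one of them, say $x$, has $\ell(x)\neq0$. Its character $\psi$ is a limit of characters $\psi_i\in W\lambda_i$ with $|\psi_i(z)|<1$. As $N_p$ acts trivially, $\ell$ intertwines the Bernstein subalgebras of $G_p$ and $M_p$. So the centre $\CC[X_*]^{W_M}$ of the Iwahori--Hecke algebra of $M_p$ acts on $\ell(x)$ by evaluation at $\psi$.

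The adjoint of a central element $Z$ satisfies $Z^*(\psi)=\overline{Z(\bar\psi^{-1})}$. Unitarity of $\tau$ therefore gives $\bar\psi^{-1}=w\psi$ for some $w\in W_M$. We also have $\bar\psi_i^{-1}=w_i\psi_i$ for some $w_i\in W$, and regularity forces $w_i=w$ for large $i$. Since $w$ fixes $z$, it follows that $|\psi_i(z)|=1$. This is again a contradiction.
\end{proof}

\section{A spectral gap for $\SL_2$}\label{s5}

Let $u(t)$ and $\bar u(t)$ be the upper and lower unipotent one-parameter subgroups of $\SL_2$. Fix a basis $X_1,X_2,X_3$ of $\mathfrak{sl}_2(\RR)$ consisting of nilpotent elements, and put $\cL=1-\sum X_i^2$.

\begin{prop}\label{gap}
There are absolute constants $c,C>0$ with the following property. Let $S$ be a finite set of primes and let $Q$ be large. Let $n,n'\in[Q,Q^2]$ be $S$-numbers and let $D\leq Q^{1/10}$ be a positive integer. Let $\nu$ and $\nu'$ be the uniform probability measures on
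\[
\{u(t):t\in\tfrac Dn\ZZ,\ |t|\leq Q^{-1/10}\},\qquad\{\bar u(t):t\in\tfrac D{n'}\ZZ,\ |t|\leq Q^{-1/10}\}.
\]
Then, for every vector $\xi$ in a unitary representation $\pi$ of $\SL_2(\RR)$,
\[
\|\pi(\nu'*\nu)\xi\|\leq Q^{-c}\|\xi\|+Q^C\|\cL^{-1/2}\xi\| .
\]
\end{prop}

\begin{proof}
Put $\mu=\nu*\nu'*\nu'*\nu$, so that $\pi(\mu)=\pi(\nu'*\nu)^*\pi(\nu'*\nu)$.

\emph{Step 1: solvable subgroups.} We show that
\begin{equation}\label{kesten}
\mu^{*k}(H)\leq Q^{-k/100}\qquad\text{for every solvable }H\subset\SL_2(\QQ).
\end{equation}
Let $\QQ_S=\prod_{p\in S}\QQ_p$, and write $|\cdot|_S$ for the product of the $p$-adic maximum norms. Let $(a,b)\in\QQ_S^2$, and let $j$ be uniform in an interval of at least $Q^{4/5}$ integers. The condition $|a+jb|_p\leq p^{-e}|(a,b)|_p$ confines $j$ to one class modulo $p^e$, provided that $(a,b)$ is non-zero at $p$. So if $|a+jb|_S<Q^{-1/10}|(a,b)|_S$, then $j$ lies in a prescribed class modulo some $S$-number in $[Q^{1/10},Q^{1/5}]$. There are at most $(\log Q)^{|S|}$ such numbers, so this event has probability at most $Q^{-1/15}$.

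Let $x=(x_1,x_2)$ be primitive at each $p\in S$, and let $g=\bar u(t')u(t)$ have law $\nu'*\nu$. Apply the last remark twice. Outside probability $2Q^{-1/15}$, the number $y=x_1+tx_2$ satisfies $|y|_S\geq Q^{-1/5}$, and $|x_2+t'y|_S\geq Q^{3/5}$. In all cases $|gx|_S\geq Q^{-4}$. Hence
\[
\mathbb E\,|gx|_S^{-1/100}\leq Q^{-1/200},
\]
and by symmetry the same holds with $g^{-1}$ in place of $g$.

The formula $\pi_S(g)f(x)=|g^{-1}x|_S^{-1}f(g^{-1}x)$ defines a unitary representation on $L^2(\mathbb P^1(\QQ_S))$. By Cauchy--Schwarz and a change of variable,
\[
|\langle\pi_S(\nu'*\nu)f,f'\rangle|^2\leq\Big(\mathbb E\!\int|gx|_S^{-1/100}|f|^2\Big)\Big(\mathbb E\!\int|g^{-1}x|_S^{-1/100}|f'|^2\Big).
\]
So $\|\pi_S(\mu)\|\leq Q^{-1/100}$, and $\mu^{*k}(\{1\})\leq\langle\pi_S(\mu)^k1,1\rangle\leq Q^{-k/100}$. By Kesten's formula, $\mu$ has norm at most $Q^{-1/100}$ on $\ell^2(\SL_2(\QQ))$. The same bound holds on $\ell^2(\SL_2(\QQ)/H)$ for amenable $H$, which gives \eqref{kesten}.

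\emph{Step 2: flattening.} Let $H$ be a proper closed connected subgroup of ${\rm PSL}_2(\RR)$. It fixes a point of $\mathbb P^1(\CC)$, so its commutators have trace $2$. Let $0<s<1$ and $l=\lfloor\log(1/s)/(100\log Q)\rfloor$, and suppose that $l\geq1$.

The elements of the support of $\mu^{*2l}$ have norm at most $2^l$ and a common denominator at most $Q^{16l}$. If two of them lie in $B_s^{-1}HB_s$, their commutator has trace $2+O(2^{4l}s)$, and this trace has denominator at most $Q^{64l}$. The trace is therefore $2$, and the two elements have a common eigenline. Fixing one non-central such element, if there is one, we see that all of them lie in the union of two solvable groups. For $k\geq l$, \eqref{kesten} gives
\[
\mu^{*k}(HB_s)\leq\sup_g\mu^{*l}(gHB_s)\leq\mu^{*2l}(B_s^{-1}HB_s)^{1/2}\leq Qs^b,\qquad b=\tfrac1{20000}.
\]
The final bound is trivial if $l=0$.

Let $\epsilon$ be given by Theorem \ref{flat} for $a=1/10$ and this $b$. Let $\delta\leq Q^{-4/\epsilon}$ and $k_0=\lceil\log(1/\delta)/\log Q\rceil$. For $k_0\leq k\ll k_0$, the elements of the support of $\mu^{*k}$ have norm $\delta^{-o(1)}$ as $Q\to\infty$. Hence $\mu^{*k}(H^{[s]})\leq\delta^{-\epsilon}s^b$ for all $s\geq\delta$. Since $\|\mu^{*k_0}*P_\delta\|_2\ll\delta^{-3/2}$, a bounded number of applications of Theorem \ref{flat} yields $k$ with
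\begin{equation}\label{flatk}
k\ll\log(1/\delta)/\log Q,\qquad\|\mu^{*k}*P_\delta\|_2\ll\delta^{-1/10}.
\end{equation}
By positivity, this bound also holds on $\SL_2(\RR)$.

\emph{Step 3: one dyadic range of frequencies.} Let $\xi$ be a unit vector whose spectrum for $\cL^{1/2}$ lies in $[R,2R]$, where $R\geq Q^{2/\epsilon}$. Put $\delta=R^{-2}$ and $\zeta=\cL^{-1}\xi$. Then $\xi=\zeta-\sum X_i^2\zeta$, with $\|\zeta\|\leq R^{-2}$ and $\|X_i\zeta\|\leq R^{-1}$. Also $\|X_i^2\zeta\|\ll1$, by the elliptic estimate \cite[\S6]{Nel}.

Let $H_i$ be the $ax+b$ group normalising $\RR X_i$. Plancherel's formula in the unipotent variable gives, for left Haar measure and any unit vector $\xi'$,
\[
\int_{H_i}|\langle\pi(g)X_i^2\zeta,\xi'\rangle|^2dg\ll\big\||X_i|^{-1/2}X_i^2\zeta\big\|^2\leq\|X_i\zeta\|\,\|X_i^2\zeta\|\ll R^{-1}.
\]
We have $\SL_2(\RR)={\rm SO}(2)H_i$. So $g\mapsto\langle\pi(g)\xi,\xi'\rangle$ has $L^2$-norm at most $R^{-1/2+o(1)}$ on the support of $\mu^{*k}*P_\delta$. Moreover $\|\pi(P_\delta)\xi-\xi\|\ll\delta R$. By \eqref{flatk}, $\|\pi(\mu)^k\xi\|\leq R^{-1/4}$. As $\pi(\mu)$ is positive,
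\[
\langle\pi(\mu)\xi,\xi\rangle\leq\langle\pi(\mu)^k\xi,\xi\rangle^{1/k}\leq Q^{-c}.
\]

\emph{Step 4: summation.} Let $E_j$ be the spectral projection of $\cL^{1/2}$ for $[2^j,2^{j+1})$. The self-adjoint operator $\pi(\mu)$ is uniformly bounded for the norm $\|\cL^{1/2}\cdot\|$, so $\|E_i\pi(\mu)E_j\|\ll2^{-|i-j|}$. By Step 3 and positivity, this norm is also at most $Q^{-c}$ when $2^i,2^j\geq Q^{2/\epsilon}$. By Schur's test, the compression of $\pi(\mu)$ to the sum of these ranges has norm $O(Q^{-c}\log Q)$. The remaining component of any $\xi$ has norm at most $2Q^{2/\epsilon}\|\cL^{-1/2}\xi\|$.
\end{proof}

\section{Pairs of horospheres}\label{s6}

Put $G_T=\{g\in G:\|g\|\leq e^T\}$ and $N=\bN(\RR)$. A \emph{$T$-cutoff} is a function $\omega$ supported in $G_T$ such that $|\omega|\leq e^T$ and $|\omega(\exp(V)g)-\omega(g)|\leq e^T|V|$ for all $V$ in the Lie algebra.

We say that $F\in L^2_{\rm loc}(G)$ is \emph{$(n,T)$-periodic} if it is left invariant under $\exp(\frac{D_0}n\fn(\ZZ))$ for some positive integer $D_0\leq e^T$. It is then invariant under a lattice in $N$. We say that it has \emph{mean zero} if its averages along the left $N$-orbits vanish.

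\begin{prop}\label{pair}
Let $S$ be a finite set of primes, $n,n'$ two $S$-numbers, and $T$ large. Let $F$ be $(n,T)$-periodic of mean zero, and let $F'$ be $(n',T)$-periodic. Let $\omega$ be a $T$-cutoff, and let $\gamma\in\bG(\QQ)\setminus\bP(\QQ)$ satisfy $\|\gamma\|\leq e^T$. Then
\[
\Big|\int_G\omega(g)F(g)\overline{F'(\gamma_\infty g)}\,dg\Big|\leq e^{CT}\min(n,n')^{-c}\,\|F\|_{G_{CT}}\|F'\|_{G_{CT}} .
\]
\end{prop}

\begin{proof}
Normalise the two norms on the right to be $1$. Put $Q=\min(n,n')^{c_1}$ and $R=Q^{c_2}$, for small constants $c_1,c_2$. We may assume that $R\geq e^T$, since otherwise Cauchy--Schwarz suffices.

\emph{Step 1: many copies of $\SL_2$.} Write $\gamma=b_1wb_2$ with $b_1,b_2\in\bP(\QQ)$. Here $w$ is a fixed representative of a non-trivial element of the relative Weyl group, of minimal length in its double coset for $\bM$. The Bruhat coordinates are regular functions on each cell, so we may take $\|b_i\|\leq e^{CT}$. By minimality, $w$ keeps the positive roots of $\bM$ positive and sends $-\alpha$ to a root of $\bN$. Hence $\Ad(w^{-1})\fn$ contains $\fg^{-\alpha}$ and is normalised by $\bN_0\cap\bM$.

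Let $V\in{\rm Lie}(\bN_0\cap\bM)$ and $E_0\in\fg^\alpha$ have integer coordinates in $[1,R]$. By the Jacobson--Morozov theorem, $E_0$ and the coroot of $\alpha$ extend to an $\mathfrak{sl}_2$-triple with third member $E_0'\in\fg^{-\alpha}(\QQ)$. This element solves a linear system, so its height is $O(R^C)$. Put
\[
E=\Ad(b_2^{-1}\exp V)E_0,\qquad E'=\Ad(b_2^{-1}\exp V)E_0' .
\]
Then $E$ and $\Ad(\gamma)E'$ lie in $\fn(\QQ)$. If $c_2$ is small, we have $|E|,|E'|\leq Q^{1/100}$. There is also a positive integer $D\leq Q^{1/100}$ such that $F$ is invariant under $\exp(\frac DnE)$ and $F'(\gamma_\infty\cdot)$ is invariant under $\exp(\frac D{n'}E')$.

The component $E_1$ of $E$ in $\fg_1$ is a polynomial in $(V,E_0)$ of bounded degree. By \eqref{gen}, its values span $\fg_1$. So any non-zero linear form on $\fg_1$ vanishes at $E_1$ for a proportion $O(1/R)$ of our choices.

\emph{Step 2: a direction in which $F$ oscillates.} Let $\mathsf A F(g)$ be the mean of the periodic function $t\mapsto F(\exp(tE)g)$. We claim that, on average over $(V,E_0)$,
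\begin{equation}\label{osc}
\|\mathsf AF\|_{G_T}^2\ll R^{-1}.
\end{equation}
Let $N_d=\exp\bigoplus_{j\geq d}\fg_j(\RR)$. Fourier expansion along the central series gives $F=\sum_{d,\chi}F_{d,\chi}$. Here $\chi$ is a non-zero linear form on $\fg_d$, and $F_{d,\chi}$ transforms under $N_d$ by the character $e^{2\pi i\chi}$. There is no constant term, as $F$ has mean zero. Each $F_{d,\chi}$ has the same periods as $F$.

The operator $\mathsf A$ preserves the transformation law of $F_{d,\chi}$. By Parseval's identity for each $d$, it suffices to prove \eqref{osc} for a single $F_{d,\chi}$, with its own squared norm on $G_{T+O(1)}$ as a factor on the right.

If $d=1$, then $\mathsf AF_{1,\chi}=0$ unless $\chi(E_1)=0$, and Step 1 applies. If $d\geq2$, use \eqref{gen} to choose a basis vector $Z$ of $\fg_{d-1}\cap\fn(\ZZ)$ such that $\chi([\cdot,Z])$ is non-zero on $\fg_1$. By Step 1 we may assume that $\chi([E_1,Z])\neq0$. For $s\in\frac{D_0}n\ZZ$ we have
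\[
F_{d,\chi}(\exp(tE)\exp(sZ)g)=e^{2\pi ist\chi([E_1,Z])}F_{d,\chi}(\exp(tE)g).
\]
Thus the numbers $\mathsf AF_{d,\chi}(\exp(sZ)g)$ are Fourier coefficients, at distinct frequencies, of $t\mapsto F_{d,\chi}(\exp(tE)g)$. Apply Bessel's inequality to those with $|s|\leq1$, and integrate over $g$. This gains a factor $D_0/n\leq R^{-1}$ and proves the claim. Fix $(V,E_0)$ satisfying \eqref{osc}.

\emph{Step 3: conclusion.} Let $\pi$ be the representation of $\SL_2(\RR)$ on $L^2(G)$ by left translations, through the homomorphism defined by $E$ and $E'$. Define $\nu,\nu'$ as in Proposition \ref{gap}, using $D$ and divisors of $n,n'$ in $[Q,Q^2]$. Put $\xi=\omega F$ and $\xi'=\omega'F'(\gamma_\infty\cdot)$, where $\omega'$ is a $2T$-cutoff equal to $1$ on $G_T$.

The integral in the statement is $\langle\xi,\xi'\rangle$. By periodicity, $\pi(\nu)$ moves $\xi$, and $\pi(\nu')$ moves $\xi'$, by at most $e^{CT}Q^{-1/20}$. It therefore suffices to bound $\|\pi(\nu'*\nu)\xi\|$.

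Write $F-\mathsf AF=\partial_EF_1$, where $\partial_E$ is the left derivative along $E$ and $\|F_1\|_{G_T}\leq D/n$. Then
\[
\xi=\omega\,\mathsf AF+\xi_1,\qquad\xi_1=\partial_E(\omega F_1)-(\partial_E\omega)F_1 ,
\]
and $\|\cL^{-1/2}\xi_1\|\leq e^{CT}Q/n$. Proposition \ref{gap}, applied to $\xi_1$, gives
\[
\|\pi(\nu'*\nu)\xi\|\leq e^{CT}(R^{-1/2}+Q^{-c}+Q^{C}/n).
\]
This suffices if $c_1$ is small.
\end{proof}

\section{A Bessel inequality below the cusp}\label{s7}

\subsection{The inequality}
Let $S$ be a finite set of good primes. For constants $\eta,C_0>0$, put
\[
Y_T=\{y\in Y:-T\leq h(y)\leq-T/(8r),\ \rho(y)\leq\eta T\}.
\]
Consider the functions in $L^2(Y)$ that vanish outside $Y_T$, have zero constant term along $\bN$, and are fixed by $\Pi_n$ for some $S$-number $n\geq e^{C_0T}$. Let $\mathcal A_T$ be the set of orthogonal sums of at most $2^{|S|}$ such functions. The summands may have different $n$.

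A \emph{sheet} is a coset $Z=\bP(\QQ)\gamma$ with $\gamma\in\bG(\QQ)$. For $g\in G$, put $F_Z(g)=F(\gamma g)$. The Poincar\'e series $\theta_F=\sum_ZF_Z$ is a function on $\Gamma\backslash G$, and $\langle\varphi,\theta_F\rangle=\int_Y\varphi\bar F$.

\begin{teo}\label{bessel}
There are $\eta,C_0,C>0$, independent of $S$, with the following property. Let $T_1$ be large, let $T_{j+1}\geq2T_j$, and let $F_j\in\mathcal A_{T_j}$ for $1\leq j\leq J$. Then
\[
\Big\|\sum_j\theta_{F_j}\Big\|^2_{\Gamma\backslash G}\leq C\sum_j\|F_j\|_Y^2 .
\]
\end{teo}

For functions $f,f'$ on $G$ and $x\in\bG(\QQ)$, write
\[
\langle f,f'\rangle_{\omega,x}=\int_G\omega(g)f(g)\overline{f'(x_\infty g)}\,dg .
\]

\subsection{Distinct sheets}

\begin{lem}\label{off}
Let $A\geq1$, let $T$ be large and let $F\in\mathcal A_T$. If $\omega$ is an $AT$-cutoff and $\|x\|\leq e^{AT}$, then
\[
\Big|\langle\theta_F,\theta_F\rangle_{\omega,x}-\sum_Z\langle F_{Zx},F_Z\rangle_{\omega,x}\Big|\leq e^{(CA-cC_0)T}\|F\|^2 .
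\]
\end{lem}

\begin{proof}
By \eqref{rep}, each sheet that contributes has a representative $\gamma$ of height at most $e^{CAT}$. There are at most $e^{CAT}$ of these.

We have $F_Z(g)=F^\gamma(\gamma_\infty g)$, where $F^\gamma(g)=F(g\gamma_f)$. For $u\in\bN(\QQ)$ we have $F^\gamma(u_\infty g)=F(gu_f^{-1}\gamma_f)$. By Section \ref{proj}, a summand of $F$ fixed by $\Pi_n$ therefore gives an $(n,CAT)$-periodic summand of $F^\gamma$: take for $D_0$ a fixed multiple of a fixed power of the denominator of $\gamma$. This summand has mean zero, by strong approximation for $\bN$. Its norm on $G_{T'}$ is at most $e^{C(T'+AT)}\|F\|$, as we see by counting rational points of bounded height.

A pair of sheets, with representatives $\gamma,\gamma'$, is omitted from the sum in the statement exactly when $\gamma'x\gamma^{-1}\notin\bP(\QQ)$. Apply Proposition \ref{pair} to each such pair and each pair of summands.
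\end{proof}

\subsection{Equidistribution of the sheets}
Put $G_S=\prod_{p\in S}G_p$, and define $P_S$ and $K_S$ likewise. Each sheet defines a point of $P_S\backslash G_S$. We give this space its $K_S$-invariant probability measure.

\begin{lem}\label{equi}
Let $\eta$ be small and $C_0$ large. Let $F\in\mathcal A_T$, and let $\omega$ be a $T'$-cutoff, where $T'$ is large and $T'\leq cT$. Let $E\subset P_S\backslash G_S$ be invariant under a principal congruence subgroup of $K_S$ of level $q\leq e^{cT}$. Then
\[
\sum_{Z\in E}\int_G|\omega|\,|F_Z|^2\leq e^{CT'}\vol(E)\|F\|^2 .
\]
\end{lem}

\begin{proof}
We may assume that $E$ is non-empty and that $F=\Pi_nF$ with $n\geq e^{C_0T}$. Majorising $|\omega|$, we may also assume that $\omega$ is smooth and non-negative, with support in $G_{2T'}$ and the relevant derivatives at most $e^{CT'}$. Put
\[
\psi(g)=\omega(g_\infty)1_{K_f}(g_f)1_E(P_Sg_S^{-1}),\qquad\Psi(g)=\sum_{\gamma\in\bG(\QQ)}\psi(\gamma g).
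\]
Then $\Psi$ is $K_f(q)$-invariant, its derivatives are at most $e^{CT'}$, and its mean is at most $e^{CT'}\vol(E)$. We regard $\Psi$ as a function on $Y$ by evaluating it at representatives with $g_S\in P_S$. By unfolding, the sum in the statement is $\int_Y|F|^2\Psi$.

Consider the orbit $\bN(\AAA)ag_0$ of a point of $Y_T$, as in \eqref{rep}, with $g_{0,S}\in P_S$. By strong approximation, averages over it may be computed on $N$. The function $u\mapsto|F(uag_0)|^2$ is left invariant under a lattice in $N$ that has a fundamental domain within $e^{CT}/n$ of the identity. On each translate of this domain by the lattice, $\Psi(uag_0)$ varies by at most $e^{CT}/n$. We may thus replace $\Psi$ by its average over the orbit, with this error.

Apply Theorem \ref{horo} to the right translate of $\Psi$ by $g_0$. The average differs from the mean of $\Psi$ by at most $q^Ce^{CT'+C\eta T-c'T}$, for a constant $c'>0$. Since $\vol(E)\geq q^{-C}$, both errors are at most $\vol(E)$ when $\eta,c$ are small and $C_0$ is large.
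\end{proof}

We now fix $\eta$.

\begin{lem}\label{diag}
Let $F$ and $\omega$ be as in Lemma \ref{equi}. Let $y\in\bG(\QQ)$ satisfy $\|y_\infty\|\leq2$ and $\|y\|\leq e^{cT}$. Then
\[
\sum_Z|\langle F_{Zy},F_Z\rangle_{\omega,y}|\leq e^{CT'}\|y\|_S^{-c}\|F\|^2 .
\]
\end{lem}

\begin{proof}
Partition $P_S\backslash G_S$ into the orbits $E$ of a principal congruence subgroup whose level is a fixed power of $\|y\|_S$, so that the Jacobian of $y$ is constant on each $E$. Lemma \ref{equi} applies to $E$ and to $Ey$. By Cauchy--Schwarz, the sum is at most
\[
e^{CT'}\|F\|^2\sum_E\vol(E)^{1/2}\vol(Ey)^{1/2}.
\]
The last sum is the matrix coefficient at $y$ of the constant function in $L^2(P_S\backslash G_S)$. At each $p\in S$, this is the spherical function whose exponent is the half sum $\rho_M$ of the positive roots of $M_p$. At a dominant cocharacter $a$, Harish-Chandra's estimate bounds it by a polynomial in $a$ times
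\[
\max_{w\in W}p^{\langle\rho_M,wa\rangle-\langle\rho_G,a\rangle}.
\]
The exponent is at most $-\frac12\sum_\beta|\langle\beta,wa\rangle|$, where $\beta$ runs over the roots of $N_p$. These roots span, because $\bG$ is almost $\QQ$-simple and so $\bP$ contains no absolutely simple factor. The matrix coefficient is therefore $O_S(\|y\|_S^{-c})$, and $e^{T'}$ absorbs the implied constant.
\end{proof}

\subsection{Proof of Theorem \ref{bessel}}
By \eqref{rep} and reduction theory, the image of $Y_T$ in $\Gamma\backslash G$ is covered by $G_{CT}$. Take a non-negative cutoff $\omega_0$ equal to $1$ on this set, and divide it by $\max(1,\sum_{\gamma\in\Gamma}\omega_0(\gamma\,\cdot))$. This gives a constant $A$ and an $AT$-cutoff $\omega_T$ whose $\Gamma$-translates sum to $1$ over the image of $Y_T$.

We shall choose $C_0$ large in terms of $A$, and then $A'$ large in terms of both. Splitting the indices into a bounded number of classes, we may assume that $T_{j+1}\geq A'T_j$. Normalise $\sum\|F_j\|^2=1$, and put $\theta_j=\theta_{F_j}$ and $\Theta_j=\sum_{i>j}\theta_i$. We claim that
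\begin{equation}\label{cross}
|\langle\theta_j,\Theta_j\rangle_{\omega,x}|\leq e^{-T_j}\qquad\text{for all $AT_j$-cutoffs $\omega$ and all }\|x\|\leq e^{AT_j}.
\end{equation}

This implies the theorem. Indeed, take $\omega=\omega_{T_j}$ and $x=1$. Lemma \ref{off} gives $\|\theta_j\|^2\leq\|F_j\|^2+e^{-T_j}$, and \eqref{cross} gives $|\langle\theta_j,\Theta_j\rangle|\leq e^{-T_j}$. Hence $\|\sum\theta_j\|^2\leq1+3\sum e^{-T_j}\leq2$.

We prove \eqref{cross} by descending induction, the case $j=J$ being trivial. Assume it for all $i>j$, and write $T=T_j$ and $\Theta=\Theta_j$. Let $\omega'$ be a $CAT$-cutoff, and let $y\in\bG(\QQ)$ satisfy $\|y_\infty\|\leq2$ and $\|y\|\leq e^{CAC_0T}$. Expand
\[
\langle\Theta,\Theta\rangle_{\omega',y}=\sum_{i>j}\big(\langle\theta_i,\theta_i\rangle_{\omega',y}+\langle\theta_i,\Theta_i\rangle_{\omega',y}+\langle\Theta_i,\theta_i\rangle_{\omega',y}\big).
\]
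Since $A'$ is large, Lemmas \ref{off} and \ref{diag} apply to the first term. The induction hypothesis applies to the second, and also to the third after the change of variable $g\mapsto y_\infty^{-1}g$. Therefore
\begin{equation}\label{mix}
|\langle\Theta,\Theta\rangle_{\omega',y}|\leq e^{CAT}\|y\|_S^{-c}+3\sum_{i>j}e^{-T_i}\leq2e^{CAT}\|y\|_S^{-c},
\end{equation}
with $c,C$ independent of $C_0$. The case $y=1$ bounds the local $L^2$-norms of $\Theta$.

By the proof of Lemma \ref{off} and a change of variable, $\langle\theta_j,\Theta\rangle_{\omega,x}$ is a sum of at most $e^{CAT}$ integrals $\int\omega_1f\overline\Theta$ of the following kind. The function $\omega_1$ is a $CAT$-cutoff, and $f$ has norm at most $e^{CAT}$ near its support. Moreover $f$ is left invariant under the real components of
\[
y_t=\exp(tV),\qquad t\in n^{-1}\ZZ,
\]
where $V\neq0$ is a rational nilpotent element of height at most $e^{CAT}$. Passing to a divisor, we may assume that the $S$-number $n$ lies in $[e^{C_0T},e^{2C_0T}]$.

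Let $t,t'$ be independent and uniform in $n^{-1}\ZZ\cap[0,n^{-1/4}]$. The invariance of $f$ and the Lipschitz bound for $\omega_1$ give
\[
\int\omega_1f\overline\Theta=\int\omega_1(g)f(g)\,\mathbb E_t\overline{\Theta(y_{t,\infty}g)}\,dg+O(e^{CAT}n^{-1/4}).
\]
By Cauchy--Schwarz and \eqref{mix}, the squared modulus of the main term is at most $e^{CAT}\,\mathbb E_{t,t'}\|y_{t'-t}\|_S^{-c}$.

The number $n$ has $n^{o(1)}$ divisors. So, outside probability $n^{-1/4}$, the denominator of $t'-t$ is at least $n^{1/2}$, and then $\|y_{t'-t}\|_S\geq e^{-CAT}n^{c}$. Altogether
\[
|\langle\theta_j,\Theta\rangle_{\omega,x}|\leq e^{(CA-cC_0)T},
\]
which proves \eqref{cross} when $C_0$ is large.\qed

\section{Proof of the main theorem}\label{s8}

Let $S$ be a set of $m$ good primes at which $(\varphi_i)$ is non-degenerate. We may assume that $m$ exceeds a constant, since otherwise Theorem \ref{main} is trivial. Pass to a subsequence along which $\mu_{\varphi_i}\to\mu$ and the hypotheses of Proposition \ref{propagate} hold at every $p\in S$. Apply that proposition with $\epsilon=m^{-1/4}$, choosing one $t$ for all $p\in S$ and all $\alpha\in\Delta$.

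Let $\varphi=\varphi_i$ with $i$ large. Fix $\alpha$, and let $L\geq L_0$ be a power of $2$, where $L_0$ is large in terms of $S$ and $t$. In the notation of Lemma \ref{windows}, put
\[
\Omega=\Omega_L,\qquad\Omega'=\Omega_L^{(c_0L/2)},\qquad a_L=\|\varphi\|^2_{\Omega_L^{(c_0L)}},
\]
so that $\sum_La_L\ll1$. Choose $p_0\in S$ and put $S'=S\setminus\{p_0\}$.

\emph{Step 1: the frequencies are highly divisible.} For $p\in S'$, let $k_p=\lceil c_1L/\log p\rceil$. As $\log\|z(p)\|\ll\log p$, we can choose the constant $c_1$ so that $\Omega z(p)^{jk_p}\subset\Omega'$ for $0\leq j\leq r$. Proposition \ref{propagate} gives
\[
\|\varphi\|_\Omega^2\ll\|\Pi_{p^{k_p}}\varphi\|^2_{\Omega'}+m^{-1/2}a_L .
\]
Let $\mathcal N=\sum_{p\in S'}\Pi_{p^{k_p}}$, a sum of commuting projections. Let $\Xi$ be its spectral projection for $[\sqrt m,\infty)$, and put $f=\Xi\varphi$. Average the last inequality over $p\in S'$ and use $\mathcal N\leq\sqrt m+m\Xi$. We get
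\begin{equation}\label{one}
\|\varphi\|_\Omega^2\ll\|f\|^2_{\Omega'}+m^{-1/2}a_L .
\end{equation}

\emph{Step 2: the mass below the cusp is bounded.} The function $f$ is the sum, over the subsets $J\subset S'$ with $|J|\geq\sqrt m$, of
\[
\prod_{p\in J}\Pi_{p^{k_p}}\prod_{p\in S'\setminus J}(1-\Pi_{p^{k_p}})\,\varphi .
\]
These summands are orthogonal on every saturated set. They have zero constant term because $\varphi$ is cuspidal. Each is fixed by some $\Pi_n$ with $n\geq e^{c_1\sqrt mL}$.

Put $T=c_1\sqrt mL/C_0$ and $F_L=1_{Y_T}f$. Then $F_L\in\mathcal A_T$, and $b_L=\|F_L\|^2$ equals $\langle\varphi,\theta_{F_L}\rangle$. For any finite set of values of $L$, Theorem \ref{bessel} gives
\[
\sum_Lb_L\leq\Big\|\sum_L\theta_{F_L}\Big\|\ll\Big(\sum_Lb_L\Big)^{1/2}.
\]
Hence $\sum_{L\geq L_0}b_L\ll1$.

\emph{Step 3: the mass is reproduced below the cusp.} The function $f$ is a Hecke eigenfunction at $p_0$ with the same parameter as $\varphi$. Translation by $z=z(p_0)$ preserves $\rho$ and lowers $h$ by $s=\kappa\log p_0$. On $\Omega'$ we have $|h|,\rho\ll L$.

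Since $T/L$ is a constant multiple of $\sqrt m$, we can choose $\gg\sqrt m$ integers $k$ such that the numbers $ks$ lie in $[T/(4r),T/(2r)]$ and are separated by a large constant multiple of $L$. For each $j\in\{1,\dots,r\}$, the sets $(\Omega'z^{jk})^{(t)}$ are then pairwise disjoint. They lie in $Y_T$, because $m$ is large.

Apply Proposition \ref{propagate} at $p_0$ to $f$, $\Omega'$ and each of these $k$. Square and average over $k$. The terms with $j\geq1$ contribute $O(m^{-1/2}b_L)$, and the term $j=0$ contributes $O(\epsilon^2a_L)$. Thus
\begin{equation}\label{two}
\|f\|^2_{\Omega'}\ll m^{-1/2}(a_L+b_L).
\end{equation}

Combining \eqref{one} and \eqref{two} and summing over $L$, we obtain
\[
\sum_{L\geq L_0}\|\varphi\|^2_{\Omega_L}\ll m^{-1/2}.
\]
This holds for every $\alpha\in\Delta$, and $L_0$ does not depend on $i$. By Lemma \ref{windows}(iii), there is a compact set $\mathcal C\subset\Gamma\backslash X$ such that $\mu_{\varphi_i}(\mathcal C)\geq1-Cm^{-1/2}$ for all large $i$. Since $\mathcal C$ is closed in $\Sat$, the same bound holds for $\mu$. Therefore $\mu(\partial)\leq Cm^{-1/2}$.\qed

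\end{document}
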